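# Approximating the General Quadratic Assignment Problem and Label Cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a quadratic function of an $n\times n$ permutation matrix with arbitrary non-negative coefficients can be maximized in deterministic polynomial time within a factor of $n^{0.536}$. More generally, we consider quadratic functions on the matchings in a set of $N$ elements and obtain the factor $N^{2-\sqrt3+\epsilon}$, where $2-\sqrt3<0.268$. This includes all weighted binary constraint satisfaction problems, for which the best exponent known to us was $1/3$. For Min-Rep, the minimization version of Label Cover, we lower the exponent from $1/3$ to $(3-\sqrt7)/2+\epsilon$, where $(3-\sqrt7)/2<0.178$. The algorithms round sets that are defined by approximate counting. The proof compares two notions of dimension, of which only one can see the optimal solution.

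## 1. Introduction and main results

The Quadratic Assignment Problem, in the general form of Lawler [La63], asks us to optimize a function
$$f(\sigma)=\sum_{i,j=1}^n c\bigl(i,\sigma(i);\,j,\sigma(j)\bigr)$$
on the symmetric group $S_n$. For coefficients of the product form $c(i,k;j,l)=a_{kl}b_{ij}$ we get $f(\sigma)=\langle A,\sigma B\sigma^{-1}\rangle$. With this case in mind, Barvinok [Ba06] introduced a randomized rounding of orthogonal matrices to permutations. He also showed that the optimum over the orthogonal group can be far from the optimum over $S_n$. This leaves two questions.

- How well can the maximum of $f$ be approximated in polynomial time?
- What should we round in order to obtain a good permutation?

We address them for arbitrary non-negative coefficients $c$.

**(1.1) Assignments.** Let $V$ be a set of $N$ elements with two partitions, whose classes we call *rows* and *columns*. A set $X\subset V$ is an *assignment* if it has at most one element in every row and at most one element in every column. Suppose that each pair of distinct elements of $V$ has a non-negative rational weight. The *value* of $X$ is the total weight of the pairs contained in $X$.

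Throughout the paper,
$$\kappa=2-\sqrt3=0.2679\ldots\qquad\text{and}\qquad \kappa'=\frac{3-\sqrt7}{2}=0.1771\ldots$$

**(1.2) Theorem.** *For every $\epsilon>0$ there is a deterministic polynomial time algorithm that finds an assignment whose value is at least $N^{-\kappa-\epsilon}$ times the maximum.*

**(1.3) Corollary.** *For every $\epsilon>0$ there are deterministic polynomial time algorithms for the following two problems.*

1. *Given non-negative coefficients $c$, find $\sigma\in S_n$ such that*
$$f(\sigma)\ \ge\ n^{-(4-2\sqrt3)-\epsilon}\,\max_{S_n}f.$$
2. *(Max 2-CSP) Given $n$ variables with $q$ possible values each, and weighted constraints on pairs of variables, approximate the maximum weight of simultaneously satisfied constraints within a factor of $(nq)^{\kappa+\epsilon}$, and find values that achieve this.*

The method also applies to the *Min-Rep* problem [Ko01]. Here we are given a bipartite graph on $N$ vertices, with each side partitioned into rows. Two edges are *parallel* if they join the same two rows. We seek a smallest set of vertices that spans at least one edge from every class of parallel edges.

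**(1.4) Theorem.** *For every $\epsilon>0$, Min-Rep can be approximated within a factor of $N^{\kappa'+\epsilon}$ in deterministic polynomial time.*

**(1.5) Discussion.** For non-negative coefficients of the product form, Nagarajan and Sviridenko [NS09] obtained the factor $O(\sqrt n\ln^2n)$. Makarychev, Manokaran and Sviridenko [MMS14] improved it to $O(\sqrt n)$. They also ruled out the factor $2^{\log^{1-\epsilon}n}$, unless NP has randomized quasi-polynomial algorithms. Both algorithms use the product form.

Up to a constant factor in the approximation, the general problem contains Max 2-CSP with $q=n$. For Max 2-CSP and Min-Rep, the best worst-case factors we are aware of are due to Charikar, Hajiaghayi and Karloff [CHK11]. They equal $N^{1/3}$ up to logarithmic factors, with $N=nq$ for Max 2-CSP. For $q=n$ this is $n^{2/3}$.

Smaller exponents were known under additional hypotheses. For satisfiable instances with projection constraints, Manurangsi and Moshkovitz [MM17] obtained $1/4$, and Chlamtáč, Manurangsi, Moshkovitz and Vijayaraghavan [C+17] obtained about $0.233$. The latter paper also reaches $1/4+\epsilon$ for Max 2-CSP on a random constraint graph, and proposes $1/4$ as the threshold for the problem.

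The exponent $1/4$ is that of the Densest $k$-Subgraph algorithm of [B+10]. For the corresponding minimization problem, Smallest $m$-Edge Subgraph, the exponent is $3-2\sqrt2=0.1715\ldots$ [CDK12]. Our results hold for all instances and come close to these two numbers, but do not reach them. Section 6 explains the difference.

**(1.6) Rounding definable sets.** A *system of size $N$* is a bipartite graph with sides $V_1,V_2$, edge set $E\subset V_1\times V_2$ and at most $N$ vertices, together with partitions of $V=V_1\cup V_2$ into rows and into columns. We require each row and each column to lie within one side. For $S\subset V$, let $S_i=S\cap V_i$. Let $e(S)$ be the number of edges spanned by $S$, and let $\operatorname{cov}(S)$ be the number of parallel classes containing such an edge.

We describe sets of vertices by *formulas*, whose variables range over $V$. The basic formulas are "$x=y$", "$(x,y)\in E$", "$x,y$ lie in the same row" and "$x,y$ lie in the same column". New formulas are obtained by negation, conjunction and counting. Namely, for a formula $\phi$, a tuple $x$ of variables and a rational $\rho\ge0$, the formula
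$$\#^{\rho}_x\,\phi$$
says that at least $N^\rho$ tuples $x$ satisfy $\phi$. Thus $\#^0_x$ is the existential quantifier. There are countably many formulas, and each fixed formula can be evaluated in time polynomial in $N$.

Let $M$ be the power of $2$ such that $N^2\le M<2N^2$. Let $\xi:V\to\{1,\dots,M\}$ be a random function whose values are uniform and 4-wise independent. A random polynomial of degree at most $3$ over the field with $M$ elements gives such a function, with only $M^4$ outcomes.

Given formulas $\phi_1(x,y)$ and $\phi_2(x,y)$, where $x$ is one variable and $y$ is a tuple of variables, a tuple $w$ of vertices, and integers $1\le m_1,m_2\le M$, we define the *rounding at $w$* by
$$S=\bigcup_{i=1,2}\bigl\{v\in V_i:\ \phi_i(v,w)\text{ is true and }\xi(v)\le m_i\bigr\}.$$
Let $S^\circ$ be the assignment obtained from $S$ by deleting every vertex that shares a row or a column with another vertex of $S$.

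We fix an enumeration of all pairs $(\phi_1,\phi_2)$. Let $\mathcal L_k$ be the list of all non-empty sets $S$ and $S^\circ$ obtained from the first $k$ pairs, for all $w,m_1,m_2$ and $\xi$. For fixed $k$, the list is computable in polynomial time.

**(1.7) Theorem.** *For every $\epsilon>0$ there is a $k$ with the following property. Consider a system of size $N\ge k$ and a non-empty set $Y\subset E$. Let $Y_i\subset V_i$ be the set of ends of the edges of $Y$ on side $i$.*

1. *If $Y_1\cup Y_2$ is an assignment, then $\mathcal L_k$ contains an assignment $S$ such that*
$$e(S)\ \ge\ N^{-\kappa-\epsilon}\,|Y|\left(\frac{|S_1|}{|Y_1|}+\frac{|S_2|}{|Y_2|}\right).$$
2. *If no two edges of $Y$ are parallel, then $\mathcal L_k$ contains a set $S$ such that*
$$\operatorname{cov}(S)\ \ge\ N^{-\kappa'-\epsilon}\,|Y|\left(\frac{|S_1|}{|Y_1|}+\frac{|S_2|}{|Y_2|}\right).$$

**(1.8) Discussion.** The set $Y$ stands for the unknown optimal solution, and the list $\mathcal L_k$ does not depend on it.

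The idea of guessing a few vertices of the solution and examining the sets they determine comes from [B+10], where the guessed vertices are the leaves of an explicit tree. We do not prescribe a pattern. We measure a tuple of vertices by two dimensions, $p$ and $h$. They record how small a set containing the tuple can be defined with and without the knowledge of $Y$. We then choose $w$ greedily, so as to decrease $h$ as much as possible relative to $p$.

The dimensions are the coarse pseudo-finite dimensions of Hrushovski [Hr13]; see also [BB21]. Our use of independent copies parallels the copy construction of information theory [ZY98]. The main new step is the inequality of Theorem 3.1.

In Section 2, we define the dimensions. In Section 3, we prove the inequality. In Section 4, we prove Theorem 1.7. In Section 5, we deduce Theorems 1.2 and 1.4 and Corollary 1.3. Section 6 contains some final remarks.

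## 2. Dimensions

We fix a sequence of systems, indexed by $k=1,2,\ldots$, whose sizes $N=N_k$ tend to infinity. In each system we fix a non-empty set $Y\subset E$. We usually suppress the index $k$. We also fix a non-principal ultrafilter on the positive integers. Limits are taken along it, and a statement holds for *most $k$* if the set of such $k$ belongs to it.

An *extended formula* is built as in Section 1.6, with the additional basic formula "$(x,y)\in Y$". A *point* $a$ is a sequence of tuples $a_k$ of one fixed length, where $a_k$ consists of vertices of the $k$th system. We allow the empty tuple, and write $a,b$ for concatenation. We say that $\phi(a)$ is *true* if $\phi(a_k)$ is true for most $k$.

For an extended formula $\phi(x,y)$ and a point $c$, let
$$\dim\phi(\cdot,c)=\lim_k\frac{\ln\bigl|\{x:\ \phi(x,c_k)\}\bigr|}{\ln N_k},$$
with $\ln0=-\infty$. For points $a$ and $c$, we define
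$$\begin{aligned}
h(a\mid c)&=\inf\{\dim\phi(\cdot,c):\ \phi\text{ is a formula and }\phi(a,c)\text{ is true}\},\\
p(a\mid c)&=\inf\{\dim\phi(\cdot,c):\ \phi\text{ is an extended formula and }\phi(a,c)\text{ is true}\}.
\end{aligned}$$
We omit $c$ if it is empty.

Clearly, $0\le p(a\mid c)\le h(a\mid c)$, and $h(a\mid c)$ is at most the length of $a$. Neither number increases when $c$ is extended, and both vanish if $a$ is a part of $c$.

If $\phi(a,c)$ is true, then $\dim\phi(\cdot,c)$ is the supremum of the $\rho$ for which $\#_x^\rho\phi(x,c)$ is true. Hence $h(a\mid c)$ and $p(a\mid c)$ depend only on which extended formulas are true at $a,c$.

The next two lemmas are standard for such dimensions. We include the proofs.

**(2.1) Lemma.** *For all points $a,b,c$ we have*
$$h(a,b\mid c)=h(a\mid b,c)+h(b\mid c),$$
*and the same holds for $p$.*

*Proof.* Let $\phi(a,b,c)$ and $\psi(b,c)$ be true, and let $\rho>\dim\phi(\cdot,b,c)$ be rational. The formula
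$$\phi(x,y,c)\ \wedge\ \psi(y,c)\ \wedge\ \neg\#^\rho_{x'}\phi(x',y,c)$$
is true at $(x,y)=(a,b)$, and defines a set of dimension at most $\rho+\dim\psi(\cdot,c)$. This proves the inequality "$\le$".

Conversely, let $\phi(a,b,c)$ be true. Put $u=\dim\phi(\cdot,\cdot,c)$ and $v=\dim\phi(\cdot,b,c)$, so $v\ge h(a\mid b,c)$. Let $\rho$ be either $0$ or a rational number in $(0,v)$. The formula $\#_x^\rho\phi(x,y,c)$ is true at $y=b$, and defines a set of dimension at most $u-\rho$. Therefore $h(b\mid c)\le u-v$, which proves "$\ge$".

The proof for $p$ is identical. $\square$

We define
$$I_h(a;b\mid c)=h(a\mid c)-h(a\mid b,c),$$
and define $I_p$ similarly. By Lemma 2.1, these behave like mutual information. They are non-negative, symmetric in $a$ and $b$, and satisfy the chain rule
$$I(a,a';b\mid c)=I(a;b\mid c)+I(a';b\mid a,c).$$

**(2.2) Lemma.**

1. *There is a point $z=(z_1,z_2)$ such that $z\in Y$ is true and $p(z)=\dim Y$.*
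2. *For all points $a,b,c$ there is a point $a'$ such that the same extended formulas are true at $a',b$ as at $a,b$, and $I_p(a';c\mid b)=0$.*

*Proof.* For Part 2, let $u=p(a\mid b)$. Let $\phi_1,\phi_2,\ldots$ be the extended formulas true at $a,b$. Let $\psi_1,\psi_2,\ldots$ be the extended formulas with $\dim\psi(\cdot,b,c)<u$.

Let $Z_{m,k}$ be the set of tuples $x$ that satisfy $\phi_l(x,b_k)$ and $\neg\psi_l(x,b_k,c_k)$ for all $l\le m$. The conjunction of $\phi_1,\dots,\phi_m$ has dimension at least $u$. Hence, for each $m$, the set $Z_{m,k}$ is non-empty for most $k$.

Choose $a'_k\in Z_{m,k}$, where $m$ is the largest integer in $[0,k]$ for which this set is non-empty. Then every $\phi_l(a',b)$ is true and every $\psi_l(a',b,c)$ is false. Thus $p(a'\mid b,c)\ge u=p(a'\mid b)$, as required.

For Part 1, use the same argument with empty $b$ and $c$, with $u=\dim Y$, and with every $\phi_l$ equal to "$(x,y)\in Y$". $\square$

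The last lemma accounts for the rows and columns.

**(2.3) Lemma.** *Let $\sim$ be an equivalence relation on tuples, defined by a formula. Suppose that $\chi$ is an extended formula, that $\chi(a,c)$ is true, and that the tuples satisfying $\chi(\cdot,c_k)$ are pairwise inequivalent for every $k$. Let*
$$\gamma>h(a\mid c)-p(a\mid c).$$
*Then there is a formula $\phi$ such that $\phi(a,c)$ is true and, for every value of $y$, the set $\{x:\phi(x,y)\}$ has at most $N^\gamma$ elements in each equivalence class.*

*Proof.* We may assume that $\gamma$ is rational. Choose a formula $\phi_0$, true at $a,c$, with $\dim\phi_0(\cdot,c)<p(a\mid c)+\gamma$. Put
$$\phi(x,y)=\phi_0(x,y)\ \wedge\ \neg\#^\gamma_{x'}\bigl(\phi_0(x',y)\wedge x'\sim x\bigr).$$
The bound on the classes is clear.

Call a class heavy if it has at least $N^\gamma$ elements satisfying $\phi_0(\cdot,c)$. Each heavy class has at most one element satisfying $\chi(\cdot,c)$. So the tuples that satisfy $\chi(\cdot,c)$ and lie in heavy classes form a set of dimension at most $\dim\phi_0(\cdot,c)-\gamma<p(a\mid c)$. This set is defined by an extended formula, and therefore does not contain $a$. Hence $\phi(a,c)$ is true. $\square$

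## 3. An inequality for dimensions

Let $z=(z_1,z_2)$ be a point of length two. For $i\in\{1,2\}$, let $\bar\imath$ denote the other index. For a point $w$, we define
$$\begin{aligned}
\delta_i(w)&=p(z_i\mid z_{\bar\imath},w), &\qquad \beta_i(w)&=h(z_i\mid z_{\bar\imath},w)-\delta_i(w),\\
j(w)&=I_p(z_1;z_2\mid w), & \mu(w)&=I_h(z_1;z_2\mid w)-j(w).
\end{aligned}$$
All of these are non-negative, except possibly $\mu(w)$. We have
$$p(z_i\mid w)=\delta_i(w)+j(w),\qquad h(z_i\mid w)=\delta_i(w)+j(w)+\beta_i(w)+\mu(w).\tag{3.0}$$
We write $\delta_i,\beta_i,j,\mu$ for the values at the empty tuple, and put
$$D_i(w)=\delta_i-\delta_i(w)\ \ge0.$$

Informally, $N^{\delta_1}$ and $N^{\delta_2}$ are the degrees in the solution $Y$. Fixing $w$ reduces them by the factors $N^{D_i(w)}$, and independent rounding loses a further factor of $N^{\mu(w)}$. We show that for some $w$ the total loss is small.

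**(3.1) Theorem.** *We have*
$$\inf_w\ \Bigl(\max\{D_1(w),D_2(w)\}+\mu(w)\Bigr)\ \le\ \kappa \tag{3.1.1}$$
*and*
$$\inf_w\ \max\Bigl\{D_1(w),\ D_2(w),\ \frac{D_1(w)+D_2(w)+\mu(w)}2\Bigr\}\ \le\ \kappa'. \tag{3.1.2}$$

For $\theta>0$, let
$$T_\theta=I_h-(1+\theta)I_p.$$
This expression also satisfies the chain rule. We say that $w$ is *$(\theta,\eta)$-stable* if
$$T_\theta(z_i;a\mid w)\le\eta\quad\text{for } i=1,2\text{ and all points }a.$$

**(3.2) Lemma.** *For $\theta>0$ and $0<\eta<1$, every point $w$ can be extended to a $(\theta,\eta)$-stable point $w'$ such that $j(w')\le j(w)$ and*
$$\beta_i(w)-\beta_i(w')\ \ge\ \theta\bigl(\delta_i(w)-\delta_i(w')\bigr)-\eta\quad\text{for}\quad i=1,2.\tag{3.2.1}$$

*Proof.* Write $T=T_\theta$. Let $G$ be the supremum of $T(z_i;a\mid w)$ over $i=1,2$ and all points $a$. Then $0\le G\le1$. If $G\le\eta$, we stop.

Otherwise, choose $i$ and $a$ with $T(z_i;a\mid w)\ge(1-\eta/4)G$. Say $i=1$. We apply Part 2 of Lemma 2.2 with $b=(z_1,w)$ and $c=z_2$, and replace $a$ by its copy. This leaves $T(z_1;a\mid w)$ unchanged and gives
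$$I_p(z_2;a\mid z_1,w)=0.\tag{3.2.2}$$
We now extend $w$ to $w,a$.

Under this extension, the quantity $\beta_i(w)-\theta\delta_i(w)$ decreases by exactly $T(z_i;a\mid z_{\bar\imath},w)$. For $i=2$, the decrease is
$$T(z_2;a\mid z_1,w)=I_h(z_2;a\mid z_1,w)\ \ge0$$
by (3.2.2). For $i=1$, we expand $T(z_1,z_2;a\mid w)$ in two ways and obtain
$$\begin{aligned}
T(z_1;a\mid z_2,w)&=T(z_1;a\mid w)+T(z_2;a\mid z_1,w)-T(z_2;a\mid w)\\
&\ge(1-\eta/4)G+0-G\ =\ -\eta G/4.
\end{aligned}$$
Also by (3.2.2), we have $j(w,a)=j(w)-I_p(z_2;a\mid w)\le j(w)$.

The sum $h(z_1\mid w)+h(z_2\mid w)$ lies in $[0,2]$. It decreases by at least $T(z_1;a\mid w)\ge G/2>\eta/2$. Hence, if we repeat the step, we reach a stable point after finitely many steps, and the values of $G$ in these steps add up to at most $4$. Summing the inequalities above, we get (3.2.1). $\square$

**(3.3) Lemma.** *Let $g_1,g_2$ be positive non-increasing step functions on $(0,r)$, each with integral at most $B$. Then*
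$$\int_0^r\frac{dy}{\max\{g_1(y),g_2(y)\}}\ \ge\ \frac{3r^2}{4B}.$$

*Proof.* Let $A_1=\{y:g_1(y)\ge g_2(y)\}$, let $A_2$ be its complement in $(0,r)$, and let $\alpha_1,\alpha_2$ be their lengths. Then
$$B\int_{A_i}\frac{dy}{g_i(y)}\ \ge\ \int_{A_i}\int_0^r\frac{g_i(y')}{g_i(y)}\,dy'\,dy\ \ge\ \alpha_i^2+\operatorname{area}\{(y,y')\in A_i\times A_{\bar\imath}:\ y'<y\}.$$
Here we used the Cauchy–Schwarz inequality for $y'\in A_i$, and monotonicity for $y'\in A_{\bar\imath}$. The two areas add up to $\alpha_1\alpha_2$. It remains to note that
$$\alpha_1^2+\alpha_2^2+\alpha_1\alpha_2=r^2-\alpha_1\alpha_2\ge 3r^2/4.\qquad\square$$

*Proof of Theorem 3.1.* We first construct a chain of stable points, which serves for both inequalities.

Let $0<\tau<1/2$. The constants in $O(\tau)$ below are absolute. Put
$$\theta_l=\tau^{-1}(1+\tau)^{-l}\quad\text{for}\quad l=0,\dots,m,$$
where $m$ is the first index with $\theta_m\le\tau$. Thus all $\theta_l\ge\tau/2$. Let $\eta=\tau^2/(m+1)$.

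Starting from the empty tuple $w_{-1}$, we use Lemma 3.2 to extend $w_{l-1}$ to a $(\theta_l,\eta)$-stable point $w_l$. We write $D_{i,l}$, $j_l$ and $\mu_l$ for the values at $w_l$. The numbers $D_{i,l}\in[0,1]$ are non-decreasing in $l$. Summing (3.2.1) and using $\beta_i(w_m)\ge0$, we get
$$\sum_{l=0}^m\theta_l\,(D_{i,l}-D_{i,l-1})\ \le\ \beta_i+\tau.\tag{3.4}$$

Let $l\ge1$ and $d=D_{1,l}-D_{1,l-1}$. We apply the stability of $w_{l-1}$ with $i=1$ and $a=w_l$. By (3.0), it says that
$$\beta_1(w_{l-1})-\beta_1(w_l)+\mu_{l-1}-\mu_l\ \le\ \theta_{l-1}\,(d+j_{l-1}-j_l)+\eta.$$
By (3.2.1), we have $\beta_1(w_{l-1})-\beta_1(w_l)\ge\theta_ld-\eta$. Therefore,
$$j_{l-1}-j_l\ \ge\ \frac{\mu_{l-1}-\mu_l}{\theta_{l-1}}-\tau d-\frac{2\eta}{\theta_{l-1}}.$$
For any $0\le s\le m$, the stability of $w_s$ with $i=1$ and $a=z_2$ gives $j_s\ge(\mu_s-\eta)/\theta_s$. We add this to the preceding inequalities for $l=1,\dots,s$, and use $j\ge j_0$. We obtain
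$$j\ \ge\ \sum_{l=0}^s\mu_l\,\Delta_l-O(\tau),\qquad\text{where}\quad\Delta_0=\frac1{\theta_0}\quad\text{and}\quad\Delta_l=\frac1{\theta_l}-\frac1{\theta_{l-1}}>0.\tag{3.5}$$

Now let $r$ be the infimum in (3.1.1) or in (3.1.2). We may assume that $r>0$. For $w=z_i$ we have $D_i(w)=\delta_i$ and $D_{\bar\imath}(w)=\mu(w)=0$. Hence in both cases
$$r\le\delta_i\le1\quad\text{for}\quad i=1,2.\tag{3.6}$$
We take $\tau<r/2$. By (3.4), $D_{i,0}\le2\tau<r$. Let $s$ be the largest index with $D_{1,s}<r$ and $D_{2,s}<r$.

For $0<y<r$, put $g_i(y)=\theta_l$, where $l\ge0$ is the largest index with $D_{i,l}<y$. If there is no such index, put $g_i(y)=\theta_0$. The functions $g_i$ are non-increasing, and
$$\sum_{l\ge0:\ D_{i,l}<y}\Delta_l\ \ge\ \frac1{g_i(y)}-\tau.\tag{3.7}$$
We have $g_i(y)\le(1+\tau)\theta_l$ for $D_{i,l-1}<y\le D_{i,l}$, and $g_i(y)\le\tau$ for $y>D_{i,m}$. By (3.4),
$$B:=\max_i\int_0^rg_i(y)\,dy\ \le\ \max_i\beta_i+O(\tau).$$
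Since $h(z_i)\le1$ for both $i$, formulas (3.0) and (3.6) give
$$1\ \ge\ r+\mu+j+B-O(\tau).\tag{3.8}$$

*Proof of (3.1.1).* Here $\mu\ge r$, and for $l\le s$ we have
$$\mu_l\ \ge\ r-\max_iD_{i,l}\ =\ \operatorname{length}\{y\in(0,r):\ D_{1,l}<y\text{ and }D_{2,l}<y\}.$$
The sets of indices in (3.7) are initial segments. So the sum of $\Delta_l$ over their intersection is the smaller of the two sums. By (3.5), (3.7) and Lemma 3.3,
$$j+O(\tau)\ \ge\ \int_0^r\frac{dy}{\max\{g_1(y),g_2(y)\}}\ \ge\ \frac{3r^2}{4B}.$$
Hence $j+B\ge\sqrt3\,r-O(\tau)$. Substituting in (3.8) and letting $\tau\to0$, we get $1\ge(2+\sqrt3)r$. Thus $r\le\kappa$.

*Proof of (3.1.2).* Here $\mu\ge2r$. For $l\le s$, the first two entries of the maximum in (3.1.2) are smaller than $r$, so
$$\mu_l\ \ge\ (r-D_{1,l})+(r-D_{2,l}).$$
As before, (3.5) and (3.7) give
$$j+O(\tau)\ \ge\ \sum_{i=1,2}\int_0^r\frac{dy}{\max\{g_i(y),\theta_s\}}.$$
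Either $s=m$, or $D_{i,s+1}\ge r$ for some $i$, say for $i=1$. In both cases $g_1\ge\theta_s$ on $(0,r)$, and in particular $\theta_sr\le B$.

The first integral is then at least $r^2/B$ by the Cauchy–Schwarz inequality. The second is at least $3r^2/(4B)$ by Lemma 3.3, applied to $g_2$ and the constant $\theta_s$. Hence $j+B\ge\sqrt7\,r-O(\tau)$. Substituting in (3.8) and letting $\tau\to0$, we get $1\ge(3+\sqrt7)r$. Thus $r\le\kappa'$. $\square$

## 4. Proof of Theorem 1.7

The lists $\mathcal L_k$ increase with $k$, so it suffices to find a $k$ for each part separately. We may assume that $\epsilon\le1/2$. Put $\eta=\epsilon/20$. Put $R=\kappa+\epsilon/2$ in Part 1 and $R=\kappa'+\epsilon/2$ in Part 2.

Suppose that one of the parts fails for every $k$. For each $k$, choose a system of size $N_k\ge k$ and a set $Y$ for which it fails. We apply Sections 2 and 3 to this sequence. All numerical estimates below hold for most $k$.

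Let $z=(z_1,z_2)$ be the point from Part 1 of Lemma 2.2. The set $Y_i$ is defined by an extended formula and contains $z_i$. Hence
$$\delta_{\bar\imath}=p(z)-p(z_i)\ge\dim Y-\dim Y_i,$$
and so
$$|Y|/|Y_i|\ \le\ N^{\delta_{\bar\imath}+\eta}.\tag{4.1}$$

By Theorem 3.1, we can choose $w$ for which the expression in (3.1.1), respectively (3.1.2), is smaller than $R$. Put $s_i=R-D_i(w)$. Then
$$\begin{aligned}
&s_1>\mu(w)\ \text{ and }\ s_2>\mu(w)&&\text{in Part 1},\\
&s_1>0,\quad s_2>0\ \text{ and }\ s_1+s_2>\mu(w)&&\text{in Part 2}.
\end{aligned}\tag{4.2}$$
Since $\beta_i(w)+\mu(w)=h(z_i\mid w)-p(z_i\mid w)\ge0$, we have $0<\beta_i(w)+s_i+2\eta<2$ in both parts. We can therefore choose $1\le m_i\le M$ so that $q_i=m_i/M$ satisfies
$$\tfrac12N^{-\beta_i(w)-s_i-2\eta}\ \le\ q_i\ \le\ N^{-\beta_i(w)-s_i-2\eta}.\tag{4.3}$$

Choose formulas $\phi_i$, true at $z_i,w$, such that the sets $P_i=\{v\in V_i:\phi_i(v,w)\}$ satisfy
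$$|P_i|\le N^{h(z_i\mid w)+\eta}.\tag{4.4}$$
In Part 1, we also arrange that $P_i$ has at most $N^{\beta_i(w)+\mu(w)+\eta}$ elements in each row and in each column. To do so, we apply Lemma 2.3 to $a=z_i$ and $c=w$, once for rows and once for columns, with $\chi$ defining $Y_i$. We then take the conjunction of the resulting formulas with $\phi_i$.

Let $S$ be the rounding at $w$ with these $\phi_i$ and $m_i$. The vertices of $P_i$ enter $S$ with probability $q_i$, and all these events are 4-wise independent.

In each part we shall choose a set $F\subset E\cap(P_1\times P_2)$ that contains $z$ and is defined by a formula with parameter $w$. By the definition of $h$, any such set satisfies
$$|F|\ge N^{h(z\mid w)-\eta}.\tag{4.5}$$
Let $Q=e(S^\circ)$ in Part 1 and $Q=\operatorname{cov}(S)$ in Part 2. We claim that $F$ can be chosen so that
$$\mathbf E\,Q\ \ge\ \tfrac12\,q_1q_2|F|.\tag{4.6}$$

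*Part 1.* Let $F=E\cap(P_1\times P_2)$. Fix an edge $(u,v)\in F$ and condition on $u,v\in S$. By (4.2) and (4.3), the expected number of other vertices of $S$ in the rows and columns of $u$ and $v$ is at most
$$2\sum_{i=1,2}q_iN^{\beta_i(w)+\mu(w)+\eta}\ \le\ 4N^{-\eta}\ \le\ \tfrac12.$$
Hence $u,v\in S^\circ$ with conditional probability at least $1/2$. This proves (4.6).

*Part 2.* Let $F$ be the subset of $E\cap(P_1\times P_2)$ cut out by three formulas from Lemma 2.3.

First, we take $a=z$ and $c=w$. Two pairs are equivalent if their corresponding entries lie in the same rows, and $\chi$ defines $Y$. Since
$$h(z\mid w)-p(z\mid w)=\beta_1(w)+\beta_2(w)+\mu(w),$$
we ensure that each parallel class has at most $N^{\beta_1(w)+\beta_2(w)+\mu(w)+\eta}$ edges of $F$.

Next, for $i=1,2$, we take $a=z_i$ and $c=(z_{\bar\imath},w)$. The classes are the rows, and $\chi$ defines the neighbors of $z_{\bar\imath}$ in $Y$, which lie in distinct rows. This ensures that every vertex of $V_{\bar\imath}$ lies on at most $N^{\beta_i(w)+\eta}$ edges of $F$ from any one parallel class.

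Fix an edge $(u,v)\in F$ and condition on $u,v\in S$. Another edge parallel to $(u,v)$ contains $v$, or $u$, or neither. By (4.2) and (4.3), the expected number of such edges of $F$ spanned by $S$ is at most
$$q_1N^{\beta_1(w)+\eta}+q_2N^{\beta_2(w)+\eta}+q_1q_2N^{\beta_1(w)+\beta_2(w)+\mu(w)+\eta}\ \le\ 3N^{-\eta}\ \le\ \tfrac12.$$
So, with conditional probability at least $1/2$, the edge $(u,v)$ is the only edge of $F$ in its class that is spanned by $S$. This proves (4.6).

We finish both parts together. We have $\mathbf E|S_i|=q_i|P_i|$ and
$$h(z\mid w)-h(z_i\mid w)=\delta_{\bar\imath}(w)+\beta_{\bar\imath}(w).$$
By (4.3)–(4.6), and then by (4.1),
$$\frac{\mathbf E\,Q}{\mathbf E|S_i|}\ \ge\ \frac{q_{\bar\imath}|F|}{2|P_i|}\ \ge\ \frac14N^{\delta_{\bar\imath}(w)-s_{\bar\imath}-4\eta}\ =\ \frac14N^{\delta_{\bar\imath}-R-4\eta}\ \ge\ \frac14N^{-R-5\eta}\,\frac{|Y|}{|Y_i|}.$$
We multiply by $\mathbf E|S_i|$ and average over $i=1,2$. Since $5\eta=\epsilon/4$ and $N\to\infty$, we get
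$$\mathbf E\,Q\ >\ N^{-R-\epsilon/2}\,|Y|\ \mathbf E\left(\frac{|S_1|}{|Y_1|}+\frac{|S_2|}{|Y_2|}\right).$$
Some outcome of $\xi$ therefore satisfies this strict inequality without the expectations. For that outcome, the set $S^\circ\subset S$ in Part 1, or the set $S$ in Part 2, is non-empty and satisfies the inequality of the theorem.

The pair $(\phi_1,\phi_2)$ does not depend on $k$. So for most $k$ this set belongs to $\mathcal L_k$, which contradicts the choice of the systems. $\square$

## 5. Proofs of the main results

Instances of bounded size can be solved by enumeration. We may therefore assume that $N$ is large, and absorb powers of $\ln N$ by changing $\epsilon$. Let $k$ be as in Theorem 1.7.

*Proof of Theorem 1.2.* We first reduce to maximizing $e(X)$ over the assignments $X$ of a system.

Discard the pairs that lie in one row or one column, and let $W$ be the largest remaining weight. The maximum value is at least $W$. The pairs of weight at most $W/N^2$ contribute at most $W/2$ in total, and we discard them too. The others fall into $O(\ln N)$ groups, within each of which the weights differ by at most a factor of $2$. We try each group as an unweighted graph.

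Next, mark each row and each column with $1$ or $2$, uniformly and 4-wise independently. Let $V_i$ consist of the elements whose row and column are both marked $i$. Keep only $V_1\cup V_2$ and the edges between $V_1$ and $V_2$. This is a system of size $N$, and each edge survives with probability $1/8$. We try all outcomes of a sample space of polynomial size. Altogether, the reduction loses a factor of $O(\ln N)$.

Now let $X$ be an optimal assignment of a system, with $e(X)\ge1$. Let $L=\lfloor\log_2N\rfloor+1$. For powers $d_1,d_2\le N$ of $2$, consider the edges spanned by $X$ whose end in $V_i$ has degree in $[d_i,2d_i)$ within $X$, for $i=1,2$. For some $d_1,d_2$, these edges form a set $Y$ with
$$|Y|\ge e(X)/L^2\qquad\text{and}\qquad |Y_i|\le e(X)/d_i.$$

The algorithm tries all $d_1,d_2$. It puts $\operatorname{cost}(S)=d_1|S_1|+d_2|S_2|$ and repeats the following step while edges remain. In the list $\mathcal L_k$ of the current system, it chooses an assignment $S$ that maximizes $e(S)/\operatorname{cost}(S)$. It adds $S$ to the output and deletes all rows and columns that meet $S$. The current system is always regarded as having size $N$. There are at most $N$ steps, and the output is an assignment.

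Let $Y'$ be the part of $Y$ that has not been deleted. As long as $|Y'|\ge|Y|/2$, we have $|Y'|/|Y'_i|\ge d_i/(2L^2)$. By Part 1 of Theorem 1.7, the chosen set then satisfies
$$e(S)\ \ge\ \frac{N^{-\kappa-\epsilon}}{2L^2}\operatorname{cost}(S).$$
A vertex of $S_i$ causes the deletion of at most two vertices of $X$, both in $V_i$. Hence a step deletes at most $4\operatorname{cost}(S)$ edges of $Y$. The steps that begin with $|Y'|\ge|Y|/2$ thus have total cost at least $|Y|/8$. It follows that the output spans at least
$$\frac{N^{-\kappa-\epsilon}}{16L^4}\,e(X)$$
edges. $\square$

*Proof of Corollary 1.3.* For Part 1, let $V=\{1,\dots,n\}^2$ with the usual rows and columns, so $N=n^2$. The terms of $f$ with $i\ne j$ define weights on pairs of elements of $V$. We apply Theorem 1.2 and extend the resulting assignment to a permutation, which does not decrease its value. The terms with $i=j$ form a linear assignment problem, which we solve exactly. Taking the better of the two permutations loses at most a further factor of $2$.

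For Part 2, let $V$ be the set of pairs (variable, value), so $N=nq$. The rows correspond to the variables, and the columns are singletons. The weight of two elements in different rows is the total weight of the constraints that they satisfy. We apply Theorem 1.2 and give arbitrary values to the remaining variables. $\square$

*Proof of Theorem 1.4.* We regard the instance as a system whose columns are singletons. While edges remain, we choose $S\in\mathcal L_k$ that maximizes $\operatorname{cov}(S)/|S|$. We add $S$ to the output and delete all edges of the parallel classes that $S$ covers.

Let $X$ be an optimal solution, and suppose that $t$ classes remain. Let $Y$ consist of one edge spanned by $X$ from each of them. Then $|Y|=t$ and $|Y_i|\le|X|$. By Part 2 of Theorem 1.7, the chosen set satisfies
$$|S|\ \le\ N^{\kappa'+\epsilon}\,|X|\,\frac{\operatorname{cov}(S)}t.$$
The step decreases $t$ by $\operatorname{cov}(S)\ge1$, and initially $t\le N^2$. So the fractions $\operatorname{cov}(S)/t$ add up to at most $1+2\ln N$. The output therefore has at most $N^{\kappa'+\epsilon}(1+2\ln N)|X|$ vertices. $\square$

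## 6. Concluding remarks

The gap between our exponents and the numbers $1/4$ and $3-2\sqrt2$ comes entirely from the constant $3/4$ in Lemma 3.3. That constant reflects the possibility that the two sides of the solution lose their degrees at different stages of the chain. If $g_1=g_2$ in the proof of Theorem 3.1, the Cauchy–Schwarz inequality bounds $j+O(\tau)$ from below by $r^2/B$ and $2r^2/B$ in the two parts. Then (3.8) gives $1\ge4r$ and $1\ge(3+2\sqrt2)r$. We have not been able to arrange this symmetry in general. In particular, we do not know whether the general Quadratic Assignment Problem with non-negative coefficients can be approximated within $n^{1/2+\epsilon}$.

The algorithms are explicit for each $k$. However, Theorem 1.7 is proved by compactness, and we give no bound on $k$, or on the exponent of the running time, in terms of $\epsilon$.

Non-negativity of the coefficients is used both in discarding weights and in completing an assignment to a permutation. Our results do not cover coefficients of mixed signs.
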